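\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\BA}{\mathbb A}\newcommand{\BB}{\mathbb B}\newcommand{\BC}{\mathbb C}
\newcommand{\BG}{\mathbb G}\newcommand{\BH}{\mathbb H}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cZ}{\mathcal Z}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ht}{\operatorname{Ht}}\newcommand{\Int}{\operatorname{Int}}
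\newcommand{\ad}{\mathrm{ad}}\newcommand{\rf}{\mathrm f}

\begin{document}
\title[The Gross--Kudla formula over totally real fields]{Diagonal cycles and central derivatives of triple product $L$-functions over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the generalized Gross--Kudla formula for three Hilbert newforms of parallel weight 2 over any totally real field other than $\BQ$, up to a nonzero constant. There is no condition on the ramification of the forms or of the field.
\end{abstract}
\maketitle

\section{Introduction}

The formula of Gross and Zagier \cite{GZ} expresses a central derivative as the height of a Heegner point. It is used in two directions. A simple zero produces a point of infinite order, and a torsion Heegner point certifies a zero of order at least 3. Gross and Kudla \cite{GK} conjectured an analog for triple product $L$-functions, with the modified diagonal cycle \cite{GS} in place of the Heegner point. Yuan, S.~Zhang and W.~Zhang \cite{YZZ0} extended the conjecture to Hilbert modular forms of arbitrary level. We prove the following form of it.

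\begin{thm}\label{intro}
Let $F\neq\BQ$ be a totally real field. Let $\sigma_1,\sigma_2,\sigma_3$ be cuspidal automorphic representations of $\GL_{2,F}$, holomorphic of parallel weight $2$, whose central characters have trivial product. Assume that $\sigma=\sigma_1\otimes\sigma_2\otimes\sigma_3$ has root number $-1$, and let $\Sigma$ be the set of places where the local root number is $-1$. Then for all $f\in\pi$ and $\tilde f\in\tilde\pi$,
\[
\langle\Delta_f,\Delta_{\tilde f}\rangle=C\,\frac{L'(1/2,\sigma)}{L(1,\sigma,\ad)}\,\alpha(f\otimes\tilde f),
\]
where the constant $C\neq0$ depends only on $F$ and $\Sigma$.
\end{thm}

Here $\pi=\pi_1\otimes\pi_2\otimes\pi_3$, and $\pi_i$ is the space of parametrizations of the abelian variety $A_i$ of $\sigma_i$ by the Shimura curves attached to $\Sigma$. The cycle $\Delta_f$ is the image of the modified diagonal in $A_1\times A_2\times A_3$. The pairing is the Beilinson--Bloch height, and $\alpha\neq 0$ is a product of local integrals of matrix coefficients. See Section \ref{sec:sh}.

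\begin{cor}\label{introcor}
Keep the assumptions of Theorem \ref{intro}.

(1) If $\ord_{s=1/2}L(s,\sigma)=1$, then some $\Delta_f$ is nonzero. So $A_1\times A_2\times A_3$ carries a homologically trivial $1$-cycle of infinite order, as the Beilinson--Bloch conjecture predicts.

(2) If $\Delta_f=0$ for one $f$ outside the kernel of the invariant linear form on $\pi$, then $\ord_{s=1/2}L(s,\sigma)\geq3$.
\end{cor}

The unpublished manuscript \cite{YZZ0} proves the formula under restrictions on the ramification. Qiu \cite[\S5]{Qiu} quotes it for maximal levels, and deduces criteria for central vanishing order at least 3. Part (2) of the corollary gives the underlying implication at every level, independently of \cite{YZZ0}. For unitary groups, Li and Liu \cite{LL} prove a height formula in higher dimension, with restrictions at the nonsplit places. Formulas with arbitrary ramification are known for CM cycles on Shimura curves \cite{YZZ,Liu}.

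Theorem \ref{intro} is less than the full conjecture of \cite{YZZ0} in three ways. We do not evaluate $C$. We do not treat nonsplit cubic algebras. And we leave aside $F=\BQ$, where the curves can have cusps.

The outline of the proof is that of Gross--Kudla, Kudla \cite{Kud} and \cite{YZZ0}. One compares the derivative of a Siegel Eisenstein series of genus 3 with the intersection numbers of three Hecke correspondences. Test functions with regular support, and the principle that error terms should come from a nearby quaternion algebra, are taken from \cite{YZZ,YZZ0}.

The new part is Proposition \ref{bad}, which treats a bad place of arbitrary level. We do not compute the local height there. We move three copies of the Lubin--Tate or Drinfeld space independently, and show that the local height is a locally constant function of their positions. It is therefore a finite sum of trilinear periods on the nearby quaternion algebra. By Prasad's dichotomy, such periods cannot involve $\sigma$.

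\subsection*{Structure of the paper}
Section \ref{sec:sh} defines the two sides of the formula. Sections \ref{sec:gen} and \ref{sec:L} construct a kernel function for each side. Section \ref{sec:good} compares their Fourier coefficients at the good and the infinite places, and Section \ref{sec:bad} treats the bad places. Section \ref{sec:end} proves Theorem \ref{intro} and Corollary \ref{introcor}.

\section{Shimura curves and diagonals}\label{sec:sh}

Let $F\ne\BQ$ be totally real, with adeles $\BA$ and totally positive elements $F_+$. Let $N_v$ be the norm of a finite place $v$. Let $\Sigma$ be a finite set of places of odd cardinality containing the infinite ones. Let $\BB$ be the quaternion algebra over $\BA$ ramified exactly at $\Sigma$, and $q$ its reduced norm. Put $\epsilon(\BB_v)=-1$ for $v\in\Sigma$, and $\epsilon(\BB_v)=1$ otherwise. For a place $v$, the \emph{nearby algebra} $B(v)$ is the quaternion algebra over $F$ that differs from $\BB$ exactly at $v$. We identify the two away from $v$.

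For small open compact $U\subset\BB_\rf^\times$, the Shimura curve $X_U$ is smooth and projective over $F$. At each infinite place $\tau$,
\[
X_{U,\tau}(\BC)=B(\tau)^\times\backslash\BH^\pm\times\BB_\rf^\times/U .
\]
Volumes are taken for $dx\,dy/2\pi y^2$, so that $\vol(X_U)$ is the degree of the canonical class.

We recall the following from \cite[\S3.2]{YZZ}. For a simple abelian variety $A$ over $F$, consider the maps $X_U\to A$, with rational coefficients, that send the canonical class of each geometric component to $0$. If their limit over $U$ is nonzero, then $\mathrm{End}(A)_\BQ$ is a number field. Extending scalars along an embedding of this field in $\BC$ gives an irreducible representation of $\BB_\rf^\times$. One obtains exactly the Jacquet--Langlands transfers of the cuspidal representations of parallel weight 2. The dual $A^\vee$ gives the contragredient, by the pairing $(f,\tilde f)=\vol(X_U)^{-1}f\circ\tilde f^\vee$.

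Let $\cP$ denote the Poincar\'e bundle. The classes $(f\times\tilde f)^*\cP$ span a subspace $\cC_U$ of $\mathrm{Pic}(X_U^2)_\BC$ that embeds in $H^1\otimes H^1$. The limit $\cC$ of the $\cC_U$ is the direct sum of the spaces $\pi'\otimes\tilde\pi'$, for $\pi'$ as above. The canonical metrics of $\cP$ lift each $z\in\cC$ to an integrable adelic line bundle $\bar z$, linearly in $z$. Its archimedean curvature is harmonic. Put
\[
\Ht(z_1\otimes z_2\otimes z_3)=\vol(X_U)^{-2}\,\bar z_1\cdot\bar z_2\cdot\bar z_3 .
\]
This is independent of $U$ and invariant under $\BB_\rf^\times\times\BB_\rf^\times$.

Fix $\pi_1,\pi_2,\pi_3$ as above, attached to $A_i$ and $\sigma_i$, whose central characters have trivial product. Put $\pi=\pi_1\otimes\pi_2\otimes\pi_3$. For $f=f_1\otimes f_2\otimes f_3\in\pi$, push the diagonal of $X_U^3$ forward to $A_1\times A_2\times A_3$, project to $h_1(A_1)\otimes h_1(A_2)\otimes h_1(A_3)$, and divide by $\vol(X_U)$. This defines $\Delta_f$, linearly in $f$ \cite[\S\S2, 4]{Qiu}. By \cite[\S2.3]{Zha10}, the Beilinson--Bloch height, formed through the three Poincar\'e bundles, is
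\[
\langle\Delta_f,\Delta_{\tilde f}\rangle=\Ht(f\otimes\tilde f).
\]
This equation also fixes our sign convention.

The $\pi_{i,v}$ are tempered \cite{Bla}. Put $L(s,\sigma,\ad)=\prod_iL(s,\sigma_i,\ad)$ and $\alpha=\prod_{v\nmid\infty}\alpha_v$, where
\[
\alpha_v(f_v\otimes\tilde f_v)=\frac{L(1,\sigma_v,\ad)}{\zeta_v(2)^2L(1/2,\sigma_v)}\int_{F_v^\times\backslash\BB_v^\times}(\pi_v(b)f_v,\tilde f_v)\,db .
\]
The unit group of a maximal order is given volume 1. On normalized spherical vectors $\alpha_v=1$ \cite{Ich}.

\begin{thm}[Prasad \cite{Pra,Pra1}]\label{prasad}
At each place $v$, exactly one of the two quaternion algebras over $F_v$ carries a transfer of $\sigma_v$ with a nonzero invariant linear form. It is the split algebra if and only if $\epsilon(1/2,\sigma_v)=1$. The form is unique up to a scalar.
\end{thm}

Moreover $\alpha_v\neq0$ when $\pi_v$ has such a form \cite[\S6.4]{SV}. From now on $\sigma$ and $\Sigma$ are as in Theorem \ref{intro}. The set $\Sigma$ is odd, and it contains the infinite places because the weights are $(2,2,2)$. By Theorem \ref{prasad}, $\Ht$ is a multiple of $\alpha$ on $\pi\otimes\tilde\pi$. So \emph{it suffices to prove the formula on one vector on which $\alpha$ does not vanish}.

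\section{Generating series of Hecke correspondences}\label{sec:gen}

\subsection*{Test functions}
For $x\in\BB_v^3$ let $T(x)=\frac12(\tr(x_i\bar x_j))$ be its moment matrix. Call $x$ \emph{regular} if all principal minors of $T(x)$ are nonzero. Then the $x_i$ are invertible and linearly independent, and $x_ix_j^{-1}$ is regular semisimple for $i\ne j$.

\begin{lem}\label{test}
For each finite $v$ there are $\phi_1,\phi_2,\phi_3\in C_c^\infty(\BB_v^\times)$ such that $\Phi=\phi_1\otimes\phi_2\otimes\phi_3$ is supported on regular triples and $\alpha_v(\pi_v(\Phi))\neq0$. If $\pi_v$ is unramified, the $\phi_i$ can be taken invariant under $\cO_v^\times$.
\end{lem}

\begin{proof}
The argument is that of Ichino and W.~Zhang \cite{IZ}. We view $\pi_v(\Phi)$ as an element of $\pi_v\otimes\tilde\pi_v$. The distribution $J(\Phi)=\alpha_v(\pi_v(\Phi))$ is nonzero. Choose $f,\tilde f$ with $\alpha_v(f\otimes\tilde f)\ne0$. Since $\alpha_v$ is a product of two linear forms,
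\[
\iint(\pi_v(b)\pi_v(\Phi)\pi_v(b')f,\tilde f)\,db\,db'=cJ(\Phi),\qquad c\neq0.
\]
Write out $\pi_v(\Phi)$ as an integral. The resulting triple integral converges absolutely. Indeed, Harish-Chandra's function satisfies $\int_K\Xi(bkb')\,dk=\Xi(b)\Xi(b')$, and it is integrable on the diagonal subgroup. So $J$ is a locally integrable function. It is therefore nonzero on the regular set, which is open and of full measure. Pure tensors with regular support span the test functions on this set. For the last assertion, average each $\phi_i$ over $\cO_v^\times$.
\end{proof}

Start with a finite set $S$ of at least two finite places. It should contain those in $\Sigma$, those dividing $2\operatorname{disc}F$, and those where $\sigma$ ramifies. Choose $\phi_{i,v}$ by Lemma \ref{test} for $v\in S$. Let $\mu_0\subset\cO_F^\times$ be the subgroup fixing these functions. By Chevalley's theorem \cite{Che}, $\mu_0^2$ contains a congruence subgroup. Add the primes of its modulus to $S$, and choose $\cO_v^\times$-invariant functions there by the lemma. This does not change $\mu_0$.

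Fix one more place $w\notin S$ with $F_w=\BQ_p$. Let
\[
t=[\GL_2(\cO_w)\diag(p,p^{-1})\GL_2(\cO_w)]-(p^2+p).
\]
This Hecke operator is its own transpose, preserves geometric components, and has degree 0. It acts on each $\pi_i$ by a nonzero scalar, by temperedness. Put $\phi_{i,w}=t^3*\mathbf 1_{M_2(\cO_w)}$, and $\phi_{i,v}=\mathbf 1_{M_2(\cO_v)}$ at the remaining finite places.

Finally, take $U$ maximal outside $S$ and a deep principal congruence subgroup at $S$. We require that the $\phi_i$ are bi-$U$-invariant, that $-1\notin U$, and that $F_+\cap q(U)\subset\mu_0^2$.

\subsection*{Hecke correspondences}
Let $\phi$ be one of the $\phi_i$. For $c\in\BA_\rf^\times$, let $Z(c,\phi)$ be the correspondence
\[
P\longmapsto \frac{1}{[F_+\cap q(U):(F^\times\cap U)^2]}\sum_{x\in\BB_\rf^\times/U,\ q(x)\in c\,q(U)}\phi(x)\,Px .
\]
For $\nu\in\BA_\rf^\times$, let $M^\nu\subset X_U^2$ be the union of the components containing points $([z_1,h_1],[z_2,h_2])$ with $z_j\in\BH$ and $q(h_1)=\nu q(h_2)$. It is defined over $F$. For $a\in F_+$, the divisor $Z(a/\nu,\phi)$ lies on $M^\nu$. By the choice of $U$, its pullback to $\BH^2$ is
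\begin{equation}\label{unif}
\sum_{y\in B(\tau),\ q(y)=a}\phi(h_1^{-1}yh_2)\,\{z_1=yz_2\}.
\end{equation}

Each such $Z$ is of the form $tZ'$ with $Z'$ of degree 0. Define
\begin{equation}\label{green}
G_v(P,Q)=\langle Z'P,\,tQ\rangle_v .
\end{equation}
Here $\langle\ ,\ \rangle_v$ is N\'eron's local symbol, signed so that on a smooth model it is the intersection number times $\log N_v$. N\'eron's symbols describe the canonical metrics of $\cP$. Hence $Z\in\cC_U$, and the $G_v$ are the Green functions $-\log\|1\|_v$ of $\bar Z$.

\begin{lem}\label{ordinary}
For $i=1,2,3$, let $C_i$ be a Hecke curve $Q=Px_i$ with $x_{i,S}$ in the support of $\phi_{i,S}$. Then no two $C_i$ share a component, and the three have no common point. The same holds for their reductions on the ordinary locus, at any place $v\notin\Sigma$.
\end{lem}

\begin{proof}
Let $P$ be a point of the tower which is of characteristic 0 or ordinary. Modulo the center, the prime-to-$v$ parts of its self-isogenies lie in a field $K$. This field is $F$ or a CM extension of $F$, and it is $F$ at a generic point \cite[\S11]{Car}. Pick $u\in S$ with $u\ne v$. At a common point, after changing the $x_i$ within their double cosets, the relevant $x_{i,u}x_{j,u}^{-1}$ lie in $K_u$. This contradicts regularity at $u$.
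\end{proof}

\subsection*{The geometric kernel}
Let $\BG\subset\GL_2^3$ be the group of triples with equal determinants, and put $[\BG]=\BA^\times\BG(F)\backslash\BG(\BA)$. Every class in $[\BG]$ has a representative with determinant in $\BA_\rf^\times$. Let $\omega$ be the Weil representation for $(\BB,q)$, extended to similitudes in the usual way. Put $d(\nu)=\diag(1,\nu)$.

Let $g\in\GL_2(\BA)$ have determinant $\nu\in\BA_\rf^\times$. Let $\theta_\tau(g,\phi)$ be the Kudla--Millson theta series of $B(\tau)$ \cite{KM}. It is a closed $(1,1)$-form on $M^\nu_\tau(\BC)$, at a sufficiently deep level, and it is automorphic of weight 2 in $g$. Because of the factor $t$, its constant term vanishes. Its class is then the generating series of the divisors \eqref{unif} for $\omega(g)\phi$. This is an element $z(g)\in\cC$ independent of $\tau$.

Define $\widehat Z(g,\phi)$ by changing the Green function of $\overline{z(g)}$ at each $\tau$. We add the unique smooth function, of mean zero on each component, that makes the curvature equal to $\theta_\tau(g,\phi)$. The construction is linear and continuous in the forms $\theta_\tau$. Therefore
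\[
\cZ(g)=\vol(M^\nu)^{-1}\,\widehat Z(g_1,\phi_1)\cdot\widehat Z(g_2,\phi_2)\cdot\widehat Z(g_3,\phi_3)
\]
is a smooth function of moderate growth on $[\BG]$, independent of the level.

For $\varphi_i\in\sigma_i$ of weight $-2$, integrate $\widehat Z(g\,d(\nu),\phi_i)\varphi_i(g\,d(\nu))$ over $g\in\SL_2(F)\backslash\SL_2(\BA)$. As $\nu$ varies, the underlying classes glue to the Shimizu lift $\theta(\varphi_i,\phi_i)\in\pi_i\otimes\tilde\pi_i$. The curvature of the integral lies in a discrete series of weight 2, so it is harmonic. Hence the added function integrates to zero, and the integral is $\overline{\theta(\varphi_i,\phi_i)}$. Write $\varphi=\otimes\varphi_i$ and $\theta(\varphi)=\otimes\theta(\varphi_i,\phi_i)$. Averaging over $\nu$ gives
\begin{equation}\label{geo}
\int_{[\BG]}\cZ(g)\varphi(g)\,dg=c_1\Ht(\theta(\varphi)),
\end{equation}
where $c_1>0$ depends only on the Haar measures.

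We now describe the Fourier coefficients. Call $g$ \emph{standard} if $g_i=g_{i,\infty}d(\nu)$, where $\nu\in\BA_\rf^\times$ is trivial at $S$ and $g_{i,\infty}\in\SL_2(F_\infty)$ is upper triangular with positive diagonal. If $g_{\infty}$ sends $\sqrt{-1}$ to $(u_\tau+\sqrt{-1}\,r_\tau)_\tau$, put
\[
e_a(g)=|\nu|^{-1}\prod_\tau r_\tau\exp\bigl(2\pi\sqrt{-1}\,\tau(a)(u_\tau+\sqrt{-1}\,r_\tau)\bigr).
\]
Let $\xi(y)$ be Kudla's Green function for $\{z_1=yz_2\}$ \cite{Kud}. It has a singularity of type $-\log|\cdot|^2$, and it is smooth if $\tau(q(y))<0$. Put
\[
\Xi_{a,\tau}=\sum_{y\in B(\tau),\ q(y)=a}\phi(h_1^{-1}yh_2)\,\xi(\sqrt{r_\tau}\,y).
\]
The $a$-th coefficient of $\widehat Z(g,\phi)$ is $e_a(g)$ times the divisor $Z(a/\nu,\phi)$, with Green functions \eqref{green} at the finite places and $\frac12\Xi_{a,\tau}$ at $\tau$. Indeed, $\frac12\Xi_{a,\tau}$ has the required curvature, and both it and $G_\tau$ have mean zero because of the factor $t$. If $a\notin F_+$, the divisor and the finite Green functions are taken to be zero.

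By Lemma \ref{ordinary}, the $a=(a_1,a_2,a_3)$-th coefficient of $\cZ$ at a standard $g$ is a sum of local intersection numbers:
\[
\cZ_a(g)=\sum_v\cZ_{a,v}(g).
\]

\section{Triple product $L$-functions}\label{sec:L}

Let $\Phi=\phi_1\otimes\phi_2\otimes\phi_3$, completed by Gaussians at infinity. It defines a Siegel--Weil section $\mathsf f_0$ of the degenerate principal series $I(s)$ of $\mathrm{GSp}_6(\BA)$ at $s=0$. On $\mathrm{Sp}_6$ the inducing character is $|\det|^{s+2}$. We extend $\mathsf f_0$ to a holomorphic section $\mathsf f_s$ as follows.

Outside $S\cup\{w\}$, take the standard section. At $w$, Eichler's commutation relation writes $\phi_{i,w}$ as the image of $\mathbf 1_{M_2(\cO_w)}$ under a Hecke operator of $\SL_2(F_w)$. Apply these three operators to the spherical section.

Let $v\in S$. The moment map is submersive on the support of $\Phi_v$, so the pushforward $\Omega_v$ of $\Phi_v$ lies in $C_c^\infty(\mathrm{Sym}_3(F_v))$. On the big cell, with coordinate $b\in\mathrm{Sym}_3(F_v)$, the section $\mathsf f_{0,v}$ is $\epsilon(\BB_v)$ times the Fourier transform of $\Omega_v$. So it has compact support in the big cell. Let $\mathsf f_{s,v}$ be supported on the big cell and given by the same function of $b$ for all $s$.

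Let $E(g,s)$ be the Eisenstein series of $\mathsf f_s$. Let $E'(g)$ be its derivative at $s=0$, restricted to $\BG\subset\mathrm{GSp}_6$.

\begin{prop}\label{ana}
There is $c_2\neq0$, depending only on $F$, $\Sigma$ and the measures, such that
\[
\int_{[\BG]}E'(g)\varphi(g)\,dg=c_2\,\frac{L'(1/2,\sigma)}{L(1,\sigma,\ad)}\,\alpha(\theta(\varphi)).
\]
Moreover, $\alpha(\theta(\varphi))\neq0$ for some $\varphi$.
\end{prop}

\begin{proof}
We may assume that $\varphi$ is factorizable, with Whittaker function $\otimes W_v$. We use three known identities. The sign $\doteq$ means equality up to a nonzero constant of the allowed kind. This absorbs the infinite places, where all data are fixed.

First, by Garrett \cite{Gar} and Piatetski-Shapiro--Rallis \cite{PSR},
\[
\int_{[\BG]}E(g,s)\varphi(g)\,dg\doteq\frac{L(\frac{1+s}2,\sigma)}{\zeta_F(s+2)\zeta_F(2s+2)}\prod_vZ_v(s,W_v,\mathsf f_{s,v}).
\]
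The normalized local integrals $Z_v$ are holomorphic at $s=0$ by temperedness, and almost all of them equal 1.

Second, there is a unique equivariant map $\theta_v:\sigma_{i,v}\otimes\mathcal S(\BB_v)\to\pi_{i,v}\otimes\tilde\pi_{i,v}$ up to a scalar. Normalize it so that its contraction is
\[
\frac{\zeta_v(2)}{L(1,\sigma_{i,v},\ad)}\int_{N(F_v)\backslash\SL_2(F_v)}W(g)\,\omega(g)\phi(1)\,dg .
\]
Then $\theta(\varphi_i,\phi_i)\doteq L(1,\sigma_i,\ad)\otimes_v\theta_v(W_{i,v},\phi_{i,v})$. See \cite{Wal} and \cite[\S2.2 and Chapter 4]{YZZ}.

Third, Ichino's local identity \cite[\S5]{Ich}, which holds for both local quaternion algebras, gives
\[
\prod_vZ_v(0,W_v,\mathsf f_{0,v})\doteq\prod_{v\nmid\infty}\alpha_v\bigl(\otimes_i\theta_v(W_{i,v},\phi_{i,v})\bigr).
\]
Since $L(1/2,\sigma)=0$, only the values $Z_v(0)$ enter the derivative. The formula follows.

For $\phi\in C_c^\infty(\BB_v^\times)$, the Kirillov model describes $\theta_v(W,\phi)$, up to a nonzero scalar, as
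\[
\int_{\BB_v^\times}\phi(x)\,W\bigl(d(q(x))^{-1}\bigr)\,|q(x)|\,\pi_{i,v}(x)\,d^\times x .
\]
The Kirillov model contains $C_c^\infty(F_v^\times)$, so this equals $\pi_{i,v}(\phi)$ for a suitable $W$. Make this choice at $S$, and take spherical vectors elsewhere. Then $\alpha(\theta(\varphi))\ne0$ by Lemma \ref{test}.
\end{proof}

We use self-dual measures. For nonsingular $T\in\mathrm{Sym}_3(F_u)$, the set $\{x\in\BB_u^3:T(x)=T\}$ is empty or a torsor under $\SO(\BB_u)$. Its quotient measure corresponds to a Haar measure independent of $T$. For a global quaternion algebra $B$, these measures multiply to the Tamagawa measure of $\SO(B)$, which has mass 2.

Let $I_{T,u}(g)$ be the integral of $\omega(g)\Phi_u$ over this set. The local Whittaker integral of $\mathsf f_s$ satisfies
\[
W_{T,u}(g,0)=\epsilon(\BB_u)I_{T,u}(g).
\]
Put $I^v_T=\prod_{u\neq v}I_{T,u}$.

\begin{lem}\label{fourier}
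At a standard $g$, the $a$-th Fourier coefficient of $E'$ is $\sum_{v\notin S}E'_{a,v}(g)$, where
\[
E'_{a,v}(g)=-\epsilon(\BB_v)\sum_TW'_{T,v}(g,0)\,I_T^v(g).
\]
Here $v$ may be infinite, and $T$ runs over the nonsingular matrices with diagonal $a$ that are represented by $B(v)$. The coefficient vanishes if some $a_i=0$.
\end{lem}

\begin{proof}
At $u\in S$ we have $g_u=1$, and the section is supported on the big cell. So the $T$-th coefficient of $E(g,s)$ is $\prod_uW_{T,u}(g,s)$ for every $T$. For $u\in S$ the factor is $\epsilon(\BB_u)\Omega_u(T)$, independently of $s$. It vanishes unless all principal minors of $T$ are nonzero and $\BB_u$ represents $T$.

A nonsingular $T$ is represented by $\BB_u$ if and only if $\BB_u\cong T\oplus\langle\det T\rangle$. Since $\BB$ is not global, this fails at some place. A nonzero derivative requires that it fails at exactly one place $v$, and then $v\notin S$. By Hilbert reciprocity, $T\oplus\langle\det T\rangle\cong B(v)$. Finally $\prod_{u\ne v}\epsilon(\BB_u)=-\epsilon(\BB_v)$.
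\end{proof}

\section{Good places and infinite places}\label{sec:good}

Let $v\notin S$ be finite and put $B=B(v)$. The maximal order of $B_v$ is the endomorphism ring of the formal $\cO_v$-module of height 2 over $\overline{\mathbb F}_v$. Let $y\in B_v^3$ have nonsingular moment matrix $T$. In the product of two deformation spaces, let $\Int(T)$ be the length of the locus to which all three $y_i$ lift.

\begin{lem}\label{GKe}
Assume that $F_v=\BQ_p$, or that some diagonal entry of $T$ has valuation at most $0$. Then, for the spherical section,
\[
W'_{T,v}(1,0)=(1-N_v^{-2})^2\Int(T)\log N_v .
\]
\end{lem}

\begin{proof}
For $\BQ_p$ this is the known consequence of the formulas of Gross--Keating and Kitaoka \cite{GKe,ARGOS}. We reduce the second case to it. Both sides vanish if $T$ is not integral. Otherwise we may assume that $y_1=1$. Since $v\nmid2$, we may also assume that $y_2,y_3$ are orthogonal and of trace zero, with norms of valuations $r\le r'$.

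The locus of $y_1$ and $y_2$ is the sum of the quasi-canonical divisors of levels $0\leq j\le r/2$. Keating's formula gives the length of the locus of $y_3$ on each of them, as in \cite[\S5]{GKe}. The results on quasi-canonical liftings used here hold over any $\cO_v$; see \cite{Gro} and the chapters of Wewers and Vollaard in \cite{ARGOS}. They show that $\Int(T)$ is the value at $N_v$ of a polynomial depending only on $(r,r')$.

Now $T$ is anisotropic, so its extended Gross--Keating datum is determined by $(r,r')$. By the explicit formula for the Siegel series \cite{IK}, the quotient $W'_{T,v}(1,0)/\bigl((1-N_v^{-2})^2\log N_v\bigr)$ is the value at $N_v^{1/2}$ of a Laurent polynomial depending only on $(r,r')$. The same pair $(r,r')$ occurs over $\BQ_p$ for every odd $p$. So the two expressions agree at infinitely many values, and hence identically.
\end{proof}

\begin{prop}\label{good}
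Let $g$ be standard and $v\notin S$ finite. Assume that $F_v=\BQ_p$, or that $\ord_v(a_i/\nu)\le0$ for some $i$. Then $E'_{a,v}(g)=-4\cZ_{a,v}(g)$.
\end{prop}

\begin{proof}
Both sides vanish unless all $a_i\in F_+$. The curve $X_U$ has a smooth model at $v$ \cite{Car}, and the closures of the Hecke correspondences are finite and flat over each factor. By the projection formula, \eqref{green} is the Green function of the closure of $Z$. So the local intersection number is that of the three closures, times $\log N_v$. By Lemma \ref{ordinary} they meet only at supersingular points.

The supersingular points form the set $B^\times\backslash B^\times(\BA_\rf)/\cO_{B_v}^\times U^v$. Near a pair $(h_1,h_2)$ of them, the closure of $Z(a_i/\nu,\phi_i)$ is given by the analog of \eqref{unif}. Now $y$ runs over $B$, the weight is $\phi_i^v(h_1^{-1}yh_2)$, and the divisor is the locus to which $h_{1,v}^{-1}yh_{2,v}$ lifts. At $w$ one takes a linear combination of such sums, with $y$ scaled by powers of $p$. These scalings, and the similitude $\nu_v$, act on $T$ in the same way on both sides. So we may compute as if $\nu_v=1$ and $\phi_{i,v}=\mathbf 1_{M_2(\cO_v)}$.

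A component of $X_U$ has $(N_v-1)/2$ supersingular points per unit of volume. So the sum over pairs of supersingular points, divided by $\vol(M^\nu)$, is $((N_v-1)/2)^2$ times an average over $\SO(B)\backslash\SO(B_\BA)$. The triples with moment matrix $T$ form one free orbit of $\SO(B)$. Unfolding, they contribute
\[
\Bigl(\frac{N_v-1}2\Bigr)^2\cdot\frac12\vol(\SO(B_v))\cdot\Int(T)\log N_v\cdot I_T^v(g).
\]
The norm one group of $B_v$ has volume $N_v^{-2}(N_v+1)$. Its square maps to $\SO(B_v)$ with kernel of order 2 and cokernel of order 4. So $\vol(\SO(B_v))=2N_v^{-4}(N_v+1)^2$, and the contribution is
\[
\tfrac14(1-N_v^{-2})^2\Int(T)\log N_v\cdot I_T^v(g).
\]
Now apply Lemmas \ref{fourier} and \ref{GKe}.
\end{proof}

\begin{prop}\label{arch}
For $g$ standard and $\tau$ infinite, $E'_{a,\tau}(g)=-4\cZ_{a,\tau}(g)$.
\end{prop}

\begin{proof}
After scaling the $y_i$, we may compute as if $g_\tau=1$. For $y\in B(\tau)_\tau^3$ with nonsingular moment matrix $T$, put
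\[
\Int_\tau(T)=\frac12\int_{\BH^2}\xi(y_1)*\xi(y_2)*\xi(y_3).
\]
We use the archimedean arithmetic Siegel--Weil formula of Garcia--Sankaran \cite{GaS} and Bruinier--Yang \cite{BY}. It says that, for any positive definite $T_0$,
\[
e^{2\pi\tr T}\,W'_{T,\tau}(1,0)=\Int_\tau(T)\cdot e^{2\pi\tr T_0}\,W_{T_0,\tau}(1,0).
\]
The right side is $-\Int_\tau(T)\vol(\SO(\BB_\tau))$.

The norm one group of $\BB_\tau$ has volume $4\pi^2$. The corresponding measure on $\SL_2(\BR)$ pushes forward to $2\pi^2$ times our measure on $\BH$. The group $\SO(2,2)$ has two components. So, unfolding as before, the contribution of $T$ to $\cZ_{a,\tau}(g)$ is
\[
\frac12\cdot2\Bigl(\frac{2\pi^2}{4\pi^2}\Bigr)^2\vol(\SO(\BB_\tau))\,\Int_\tau(T)\,e^{-2\pi\tr T}I^\tau_T(g).
\]
This is $-\frac14W'_{T,\tau}(1,0)I_T^\tau(g)$. Apply Lemma \ref{fourier} with $\epsilon(\BB_\tau)=-1$.
\end{proof}

\section{Bad places}\label{sec:bad}

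Fix $v\in S$, and put $B=B(v)$. This algebra is totally definite. Fix also the class of $a$ in $(F_S^\times/q(U_S))^3$. Then
\[
Z(a_i/\nu,\phi_i)=t\,\mathrm T(a_i/\nu)\,Z_i .
\]
Here $\mathrm T(c)$ is the usual Hecke operator of the prime-to-$S$ part of the ideal $(c)$, and $Z_i$ is $t^2$ times a fixed Hecke correspondence at $S$. Let $G_i$ be the Green function \eqref{green} of $Z_i$ at $v$, and $\omega_i$ its curvature.

Let $\mathrm T=(\mathrm T_1,\mathrm T_2,\mathrm T_3)$ be spherical Hecke operators away from $S$, acting on the first variable. Let $H(\mathrm T)$ be the local intersection number at $v$ of the three pairs $\mathrm T_i(Z_i,G_i)$. Write $[B]=B^\times\backslash B^\times(\BA)/B_\infty^\times$.

\begin{prop}\label{bad}
There is a function $\Psi$ on $[B]^3$, invariant under an open compact subgroup that is maximal outside $S$, such that for all $\mathrm T$,
\[
H(\mathrm T)=\int_{[B]}(\mathrm T\Psi)(b,b,b)\,db .
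\]
\end{prop}

\subsection*{Geometry at $v$}
We work with Berkovich spaces over $\BC_v$. Choose a principal congruence subgroup $U_v'\subset U_v$ contained in $xU_vx^{-1}$ for all $x$ in the supports of the $\phi_{i,v}$. Then choose $U'^v\subset U^v$ sufficiently small, and maximal at $w$. Pull everything back to $X'\times X$, where $X'=X_{U'_vU'^v}$ and $X=X_{U_vU'^v}$. This multiplies $H$ by a constant. The divisor $\mathrm T_1Z_1$ is now a combination of Shimura curves that cover $X'$ and have the same level at $v$. We recall three sets of facts.

\smallskip
(a) \emph{Uniformization} \cite{Car,Car2,RZ,Var}. Let $\cM_\infty$ be the Lubin--Tate tower if $v\notin\Sigma$, and the Drinfeld tower if $v\in\Sigma$, with quasi-isogenies of all heights. Put $\cM=\cM_\infty/U'_v$. The group $B_v^\times$ acts continuously on the left, and $\BB_v^\times$ acts on the right of the tower. There is an open subspace
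\[
X'^{\rm ss}=B^\times\backslash\cM\times(\BB_\rf^v)^\times/U'^v\ \subset\ X' .
\]
It is the tube of the supersingular points if $v\notin\Sigma$, and all of $X'$ if $v\in\Sigma$.

The period map $\cM_\infty\to\mathbb P^1$ is $B_v^\times$-equivariant and \'etale at each finite level. Its nonempty fibers on $\BC_v$-points are $\BB_v^\times$-torsors. An equation $\delta z=z\epsilon$, with $\delta\in B_v^\times$ and $\epsilon\in\BB_v^\times$, says that $\delta$ lifts to the formal module at $z$ and acts on its Tate module by $\epsilon$. So $\delta$ and $\epsilon$ have the same characteristic polynomial. For a given $z$, all such $\epsilon$ lie in one field of degree at most 2 over $F_v$.

\smallskip
(b) \emph{Skeleta.} Let $\Gamma'$ and $\Gamma$ be the skeleta of the stable models of $X'$ and $X$. Raising the level away from $v$ gives finite \'etale covers of integral models, and hence of stable models. So it gives unramified coverings of skeleta.

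If $v\notin\Sigma$, the ordinary locus is a union of affinoids with good reduction. Each retracts to a single vertex, which we call an Igusa vertex. The group $(\BB_\rf^v)^\times$ permutes these vertices through the norm \cite[\S9]{Car}. In particular $t$ kills every divisor supported on them.

The preimage $\widetilde\Gamma\subset\cM$ of $\Gamma'$ is stable under $B^\times$, which is dense in $B_v^\times$. By continuity, elements of $B_v^\times$ close to 1 act trivially on the reduction of any given affinoid. Hence $B_v^\times$ preserves $\widetilde\Gamma$. Also, an open subgroup fixes pointwise any finite set of cells of $\widetilde\Gamma$, together with the residue curves at its vertices.

\smallskip
(c) \emph{Curvature} \cite{Zha93,Gub,Zha10}. On the Raynaud uniformization, the canonical metric of $\cP$ is the product of two factors. One is the model metric from the abelian part. The other is the exponential of a bilinear function of the two tropicalizations.

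So on a component of $Z_1$, the measure $\omega_3$ consists of masses at the vertices and a constant density on each edge of the skeleton. Likewise $\omega_2\wedge\omega_3$ is supported on $\Gamma'\times\Gamma$, with a constant density on each cell. The masses and densities depend only on the slopes of the tropicalizations along the edges, and on the maps from the residue curves to the abelian part.

\subsection*{Localization}
To simplify notation, write $Z_i,G_i,\omega_i$ for their images under $\mathrm T_i$ until the end of Lemma \ref{ss}. The induction formula \cite{CLT} reads
\[
H=G_3(Z_1\cdot Z_2)+\int_{Z_1}G_2\,\omega_3+\int G_1\,\omega_2\wedge\omega_3 .
\]
The middle term involves edges that run out to the boundary of the Lubin--Tate space. We remove them by an integration by parts. On each component of $Z_1$, write
\[
\omega_3=\sum_{\xi}m_\xi\,\delta_\xi+dd^c\eta ,
\]
where $\xi$ runs over the vertices, and $\eta$ is quadratic on each edge and zero at each vertex. Extend $\eta$ by retraction to the skeleton. Since $dd^cG_2=\omega_2-\delta_{Z_2}$, the number $H$ is the total mass of
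\begin{equation}\label{mu}
\mu=(G_3-\eta)\,\delta_{Z_1\cdot Z_2}+\sum_\xi m_\xi G_2(\xi)\,\delta_\xi+\eta\,\omega_2\wedge\delta_{Z_1}+G_1\,\omega_2\wedge\omega_3 .
\end{equation}
Each term is local over $X'$, and trilinear in the three pairs $(Z_i,G_i)$.

\begin{lem}\label{ss}
The measure $\mu$ has no mass outside $X'^{\rm ss}\times X$.
\end{lem}

\begin{proof}
Assume $v\notin\Sigma$. N\'eron's symbol is an intersection number on a semistable model plus a pairing of the retractions of the two divisors to the skeleton \cite{Zha93}. If $Q$ is ordinary, the retraction of $tQ$ is zero by (b). So $G_i(P,Q)=0$, unless $(P,Q)$ reduces into one of the Hecke curves $C_i$ that make up $Z_i$.

By Lemma \ref{ordinary}, $G_3$ therefore vanishes at the ordinary points of $Z_1\cdot Z_2$, and $G_2$ vanishes at the Igusa vertices of $Z_1$. The function $\eta$ vanishes on the ordinary locus by construction. Finally, $G_1$ is the image of another function under $t$ in the first variable. By (b) it vanishes on $\{\xi\}\times\Gamma$ for each Igusa vertex $\xi$.
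\end{proof}

We return to the original $(Z_i,G_i)$. For $b\in B^\times(\BA_\rf)$ there is a local isomorphism
\[
\iota_b:\cM\to X'^{\rm ss},\qquad z\mapsto[b_vz,b^v].
\]
For $\mathbf b=(b_1,b_2,b_3)$, pull back $(Z_i,G_i)$ to $\cM\times X$ by $\iota_{b_i}\times1$. The $i$-th pullback depends only on $B^\times b_iU^v$. Its divisor is a finite combination of the graphs of the maps
\[
\iota_{b_i,x}:\cM\to X,\qquad z\mapsto[b_{i,v}zx_v,\ b_i^vx^v],
\]
with $x_v$ in the support of $\phi_{i,v}$. Let $\mu_{\mathbf b}$ be the measure \eqref{mu} formed from these three pullbacks and the skeleton $\widetilde\Gamma$. We check below that the divisors meet properly, so that $\mu_{\mathbf b}$ is defined.

The space $\cM$ maps equivariantly to $\BZ$ in the Lubin--Tate case, and to the product of $\BZ$ and the Bruhat--Tits tree in the Drinfeld case. The group $B_v^\times$ acts properly and cocompactly on the target. Pull back from it a compactly supported function $\chi$, invariant under an open subgroup, such that $\int_{B_v^\times}\chi(\beta z)\,d\beta=1$ for all $z$. Its support meets finitely many cells of $\widetilde\Gamma$. Define
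\[
\Psi(\mathbf b)=\int_{\cM\times X}\chi\,d\mu_{\mathbf b}.
\]

\subsection*{Local constancy}
Let $\cE\subset\BB_v^\times$ be an open compact set of regular semisimple elements. For $\delta\in B_v^\times$, let $N(\delta)\subset\cM(\BC_v)$ be the image of $\{z\in\cM_\infty:\delta z\in z\cE\}$.

\begin{lem}\label{fixed}
The set $N(\delta)$ is finite modulo $F_v^\times$. If it is nonempty, then $\delta$ is regular semisimple. For $\delta'$ near $\delta$, we have $N(\delta')=\beta N(\delta)$, where $\beta\in B_v^\times$ tends to $1$ as $\delta'\to\delta$.
\end{lem}

\begin{proof}
The characteristic polynomials of the elements of $\cE$ form a compact set. If that of $\delta$ is not among them, then $N(\delta')$ is empty near $\delta$, by (a).

Otherwise $\delta$ is regular semisimple. The algebra $K=F_v[\delta]$ embeds in both $B_v$ and $\BB_v$, so it is a field. Any $z$ with $\delta z\in z\cE$ lies over one of the two fixed points of $K^\times$ in $\mathbb P^1$. Write the fiber over such a point as $z_0\BB_v^\times$. Then $kz_0=z_0\rho(k)$ for an embedding $\rho:K\to\BB_v$. The point $z_0h$ satisfies our condition if and only if $h^{-1}\rho(\delta)h\in\cE$.

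These $h$ form an open set that is compact modulo $F_v^\times$, and this set is locally constant in the regular element $\delta\in K^\times$. Every $\delta'$ near $\delta$ is $\beta\delta''\beta^{-1}$, with $\delta''\in K^\times$ near $\delta$ and $\beta$ near 1. Then $N(\delta')=\beta N(\delta'')=\beta N(\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bad}]
We first describe the intersections. The maps $\iota_{b_1,x_1}$ and $\iota_{b_2,x_2}$ agree exactly on the sets $N(\delta)$, where
\[
\cE=x_{2,v}U_vx_{1,v}^{-1},\qquad\delta=b_{2,v}^{-1}\gamma b_{1,v},\qquad\gamma\in B^\times\cap b_2^vx_2^vU'^v(b_1^vx_1^v)^{-1}.
\]
The elements of $\cE$ are regular semisimple, because $\Phi_v$ has regular support. The graphs meet transversally, because the period map is \'etale and $\delta$ has simple fixed points on $\mathbb P^1$. Only those $\gamma$ in a compact subset of $B^\times(\BA_\rf)$ give points in the support of $\chi$, locally uniformly in $\mathbf b$. Since $B$ is totally definite, there are finitely many of them modulo central units.

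No point lies on all three divisors. At such a point, after changing the $x_{i,v}$ within their cosets, (a) would put $x_{2,v}x_{1,v}^{-1}$ and $x_{3,v}x_{1,v}^{-1}$ in one quadratic field. This again contradicts regularity. So $\Psi(\mathbf b)$ is defined for every $\mathbf b$.

Now move $b_{1,v},b_{2,v},b_{3,v}$ slightly. We show that each of the four terms of \eqref{mu} keeps its integral against $\chi$. We use that N\'eron's symbol is unchanged when the points of the two divisors move by a small enough distance. The bound depends only on a lower bound for the distance between their supports.

The first term is a finite sum over points of the sets $N(\delta)$. By Lemma \ref{fixed}, these points move by elements of $B_v^\times$ close to 1. They stay away from the third divisor, so the values of $G_3$ do not change. The values of $\chi$ and $\eta$ do not change, by (b) and (c).

The second term is a finite sum over vertices $\xi$ of $\widetilde\Gamma$, one sum for each graph $\iota_{b_1,x_1}$. The masses $m_\xi$ do not change, by (b) and (c). Choose an affinoid $V\subset\cM$ with Shilov boundary $\xi$ that avoids the sets $N(\delta)$. On $V$, the point $(\iota_{b_2}(z),\iota_{b_1,x_1}(z))$ stays at a distance from $Z_2$ that is bounded below. Its displacement is uniformly small. So the pullback of $G_2$ does not change on $V(\BC_v)$, and hence not at $\xi$.

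The third and fourth terms are integrals over finitely many cells of $\widetilde\Gamma$ and of $\widetilde\Gamma\times\Gamma$. By (b), the maps $\iota_{b_i}$ do not change on these cells or on their residue curves. By (c), neither the integrands nor the measures change.

Thus $\Psi$ is locally constant. Since $[B]$ is compact, $\Psi$ is invariant under an open subgroup, and it is invariant under $(U^v)^3$ by construction.

By trilinearity, $(\mathrm T\Psi)(b,b,b)$ is the integral of $\chi$ against the pullback by $\iota_b\times 1$ of the measure $\mu$ attached to the $\mathrm T_i(Z_i,G_i)$. Integrate over $b\in[B]$ and use the normalization of $\chi$. The result is a fixed positive multiple of $\mu(X'^{\rm ss}\times X)$. By Lemma \ref{ss}, this is a fixed multiple of $H(\mathrm T)$. It remains to rescale $\Psi$.
\end{proof}

\begin{cor}\label{badcor}
There is a cusp form $R_v$ on $[\BG]$, of weight $2$ and spherical outside $S$, whose Fourier coefficients at all standard $g$ are the $\cZ_{a,v}(g)$. It satisfies $\int_{[\BG]}R_v\,\varphi=0$ for all $\varphi\in\sigma$.
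\end{cor}

\begin{proof}
Decompose $\Psi$ into automorphic forms. Then $H(\mathrm T)$ is a finite combination of the Hecke eigenvalues $\lambda_{\pi'}(\mathrm T)$ of triples $\pi'$ on $B^\times$ with nonzero trilinear period. Take $\mathrm T_i=t\,\mathrm T(a_i/\nu)$. The factor $t$ kills the one-dimensional $\pi_i'$. Only finitely many classes of $a$ at $S$ contribute. So, for totally positive $a$,
\[
\cZ_{a,v}(g)=\sum_{\pi'}\kappa_{\pi'}(a)\prod_{i=1}^3\lambda_{\pi_i'}\bigl(\mathrm T(a_i/\nu)\bigr)\,e_{a_i}(g_i),
\]
with a finite sum and $\kappa_{\pi'}\in C_c^\infty((F_S^\times)^3)$. Kirillov models contain all compactly supported functions. So the term of $\pi'$ is the Fourier coefficient of a holomorphic cusp form in the transfer $\sigma'$ of $\tilde\pi'$ to $\GL_2^3$. Let $R_v$ be the sum of these forms, restricted to $\BG$.

Suppose that $\sigma'$ pairs nontrivially with $\sigma$ on $[\BG]$. By Clifford theory, $\sigma'_{i,v}\cong\tilde\sigma_{i,v}\otimes\chi_i$ for characters $\chi_i$ with $\chi_1\chi_2\chi_3=1$. Since $\pi'$ has a nonzero period, the transfer of $\sigma_v$ to $B_v$ has an invariant linear form. So does its transfer $\pi_v$ to $\BB_v$. This contradicts Theorem \ref{prasad}.
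\end{proof}

\section{The height formula and central vanishing}\label{sec:end}

\begin{prop}\label{kernel}
On $[\BG]$ we have $E'+4\cZ=4\sum_{v\in S}R_v$.
\end{prop}

\begin{proof}
Let $D$ be the difference. It has weight 2 and is spherical outside $S\cup\{w\}$. Let $g$ be standard. By Lemma \ref{fourier}, Propositions \ref{good} and \ref{arch}, and Corollary \ref{badcor}, we have $D_a(g)=0$ in two cases:
\begin{itemize}
\item some $a_i$ is zero;
\item no prime outside $S\cup\{w\}$ divides both $a_1/\nu$ and $a_2/\nu$.
\end{itemize}
We remove the coprimality condition by an argument of Atkin--Lehner type.

Fix $\nu$, $g_2$, $g_3$ and nonzero $a_2,a_3$. Let $D_1(h)$ be the $(a_2,a_3)$-th coefficient of $D(h\,d(\nu),g_2,g_3)$ in the last two variables. This is a smooth function on $\SL_2(F)\backslash\SL_2(\BA)$. Let $Q$ be the finite set of primes outside $S\cup\{w\}$ dividing $a_2/\nu$. For $u\in Q$, the function $D_1$ is invariant under $K_u=d(\nu)\SL_2(\cO_u)d(\nu)^{-1}$. Let $p_u$ be the average over the upper unipotent matrices with entry in $\varpi_u^{-1}\nu^{-1}\cO_u$.

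All Fourier coefficients of $\prod_{u\in Q}(1-p_u)D_1$ vanish on $\SL_2(F_\infty)$. By strong approximation this function is zero. Drop one factor $1-p_u$ from the product. The resulting function is invariant under $K_u$ and under a larger unipotent group. These generate $\SL_2(F_u)$, so the function is constant, again by strong approximation. Its constant term vanishes, so it is zero. By induction $D_1=0$.

Hence $D$ vanishes at all standard $g$. By strong approximation it vanishes whenever the determinant lies in $\BA_\rf^\times$ and is trivial at $S$. By weak approximation such elements are dense in $[\BG]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
Choose $\varphi$ with $\alpha(\theta(\varphi))\ne0$, by Proposition \ref{ana}. Integrate Proposition \ref{kernel} against $\varphi$. By \eqref{geo}, Proposition \ref{ana} and Corollary \ref{badcor},
\[
\Ht(\theta(\varphi))=-\frac{c_2}{4c_1}\,\frac{L'(1/2,\sigma)}{L(1,\sigma,\ad)}\,\alpha(\theta(\varphi)).
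\]
By the last paragraph of Section \ref{sec:sh}, the formula holds on all of $\pi\otimes\tilde\pi$, with $C=-c_2/4c_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{introcor}]
Write $\alpha=\ell\otimes\tilde\ell$ with nonzero invariant linear forms $\ell$ and $\tilde\ell$. Take $f,\tilde f$ with $\ell(f)\tilde\ell(\tilde f)\ne0$. If $L'(1/2,\sigma)\neq0$, then $\langle\Delta_f,\Delta_{\tilde f}\rangle\neq0$, so $\Delta_f\ne0$. This proves (1). If $\Delta_f=0$, then $L'(1/2,\sigma)=0$. The order of vanishing is odd, so it is at least 3. This proves (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bla} D.~Blasius, \textit{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.
\bibitem{BY} J.~H.~Bruinier and T.~Yang, \textit{Arithmetic degrees of special cycles and derivatives of Siegel Eisenstein series}, J. Eur. Math. Soc. 23 (2021).
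\bibitem{Car} H.~Carayol, \textit{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).
\bibitem{Car2} H.~Carayol, \textit{Non-abelian Lubin--Tate theory}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.
\bibitem{CLT} A.~Chambert-Loir and A.~Thuillier, \textit{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).
\bibitem{Che} C.~Chevalley, \textit{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan 3 (1951).
\bibitem{GaS} L.~Garcia and S.~Sankaran, \textit{Green forms and the arithmetic Siegel--Weil formula}, Invent. Math. 215 (2019).
\bibitem{Gar} P.~Garrett, \textit{Decomposition of Eisenstein series: Rankin triple products}, Ann. of Math. 125 (1987).
\bibitem{ARGOS} U.~G\"ortz and M.~Rapoport (eds.), \textit{ARGOS seminar on intersections of modular correspondences}, Ast\'erisque 312 (2007).
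\bibitem{Gro} B.~Gross, \textit{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).
\bibitem{GKe} B.~Gross and K.~Keating, \textit{On the intersection of modular correspondences}, Invent. Math. 112 (1993).
\bibitem{GK} B.~Gross and S.~Kudla, \textit{Heights and the central critical values of triple product $L$-functions}, Compositio Math. 81 (1992).
\bibitem{GS} B.~Gross and C.~Schoen, \textit{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier 45 (1995).
\bibitem{GZ} B.~Gross and D.~Zagier, \textit{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
\bibitem{Gub} W.~Gubler, \textit{Non-archimedean canonical measures on abelian varieties}, Compositio Math. 146 (2010).
\bibitem{Ich} A.~Ichino, \textit{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. 145 (2008).
\bibitem{IZ} A.~Ichino and W.~Zhang, \textit{Spherical characters for a strongly tempered pair}, appendix to W.~Zhang, Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups, Ann. of Math. 180 (2014).
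\bibitem{IK} T.~Ikeda and H.~Katsurada, \textit{An explicit formula for the Siegel series of a quadratic form over a non-archimedean local field}, J. Reine Angew. Math. 783 (2022).
\bibitem{Kud} S.~Kudla, \textit{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997).
\bibitem{KM} S.~Kudla and J.~Millson, \textit{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem{LL} C.~Li and Y.~Liu, \textit{Chow groups and $L$-derivatives of automorphic motives for unitary groups, II}, arXiv:2101.09485.
\bibitem{Liu} Y.~Liu, \textit{Motivic generating functions and $L$-derivatives of cohomological automorphic representations}, arXiv:2611.10478.
\bibitem{PSR} I.~Piatetski-Shapiro and S.~Rallis, \textit{Rankin triple $L$-functions}, Compositio Math. 64 (1987).
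\bibitem{Pra} D.~Prasad, \textit{Trilinear forms for representations of $\GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).
\bibitem{Pra1} D.~Prasad, \textit{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).
\bibitem{Qiu} C.~Qiu, \textit{Hyperelliptic Shimura curves and $L$-functions of central vanishing order at least 3}, arXiv preprint, 2025.
\bibitem{RZ} M.~Rapoport and Th.~Zink, \textit{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
\bibitem{SV} Y.~Sakellaridis and A.~Venkatesh, \textit{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem{Var} Y.~Varshavsky, \textit{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).
\bibitem{Wal} J.-L.~Waldspurger, \textit{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).
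\bibitem{YZZ0} X.~Yuan, S.~Zhang and W.~Zhang, \textit{Triple product $L$-series and Gross--Kudla--Schoen cycles}, unpublished manuscript.
\bibitem{YZZ} X.~Yuan, S.~Zhang and W.~Zhang, \textit{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies 184, 2013.
\bibitem{Zha93} S.~Zhang, \textit{Admissible pairing on a curve}, Invent. Math. 112 (1993).
\bibitem{Zha10} S.~Zhang, \textit{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).
\end{thebibliography}
\end{document}
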